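\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\oF}{\overline F}\newcommand{\oU}{\overline U}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
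\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\dv}{div}

\title[Universal families over toroidal compactifications]
{Universal families over all toroidal compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the universal families of polarized K3 surfaces, Enriques surfaces, abelian varieties, and hyperk\"ahler manifolds of type $K3^{[n]}$ or OG10 to flat families of slc $K$-trivial varieties over every toroidal compactification of the period space, viewed as a smooth stack. The fan is arbitrary and is not subdivided. This follows from a purity theorem for $K$-trivial families of any dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

The period space $F=\Gamma\backslash\bD$ of polarized K3 surfaces, Enriques surfaces, abelian varieties or hyperk\"ahler manifolds has a toroidal compactification $\oF^\Sigma$ for every admissible collection of fans $\Sigma$, see \cite{AMRT}. These spaces are built from lattices alone. It is an old problem to decide which of them carry a family of degenerate varieties.

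The usual approach is to choose an ample divisor $R$ on each variety, take the KSBA compactification of the pairs $(X,\epsilon R)$, and identify the result. For abelian varieties one gets the second Voronoi fan \cite{Ale02}. For K3 surfaces with a recognizable divisor one gets a semifan \cite{AET23,AE23}. For Enriques surfaces of degree~$2$, Alexeev, Engel, Garza and Schaffler \cite{AEGS} find five explicit semifans. Further choices of divisors are studied in \cite{Bir26}, and the hyperk\"ahler problem is discussed in \cite{KH26}. In this approach the divisor dictates the fan, and one gets a family over $\oF^\Sigma$ when $\Sigma$ refines that fan.

In this paper we start from the fan. Our main result, proved in Section~\ref{sec:toroidal}, is that every fan works.

\begin{theorem}\label{thm:main}
Let $F=\Gamma\backslash\bD$ be the period space of K3 surfaces, Enriques surfaces, abelian varieties, or hyperk\"ahler manifolds of type $K3^{[n]}$ or OG10, with a polarization of any type. For every admissible $\Sigma$, the universal family extends to a flat projective family of slc varieties with torsion canonical class over a smooth algebraic stack $\cF^\Sigma\supset[\Gamma\backslash\bD]$ whose good moduli space is $\oF^\Sigma$. This stack is Deligne--Mumford if $\Sigma$ is simplicial.
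\end{theorem}

The stack $\cF^\Sigma$ is explicit: it is the Cox construction applied to roots of the boundary divisors of $\oF^\Sigma$. It has tori as stabilizers over the non-simplicial cones. These cannot be avoided in general, already for abelian surfaces (Proposition~\ref{prop:square}). The theorem applies, for instance, to the perfect cone compactifications.

In the simplicial case we also realize $\oF^\Sigma$ as a space of pairs.

\begin{theorem}\label{thm:pairs}
In Theorem~\ref{thm:main}, suppose that $\Sigma$ is simplicial and $\oF^\Sigma$ is projective.
\begin{enumerate}
\item The extended family has an ample relative Cartier divisor $R\ge0$ such that distinct points of $\oF^\Sigma$ give non-isomorphic pairs $(X_s,R_s)$. The pairs $(X_s,\epsilon R_s)$ are KSBA stable outside a subset of $\oF^\Sigma$ of codimension at least~$2$.
\item For a fixed elliptic curve $C$, there is such a divisor on the family of products $X_s\times C$ for which all the pairs are stable. The normalization of the KSBA compactification of $F$ for the pairs $(X\times C,\epsilon R)$ is $\oF^\Sigma$.
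\end{enumerate}
\end{theorem}

Both results rest on a criterion valid for all $K$-trivial varieties, including strict Calabi--Yau varieties. Its terms are defined in Section~\ref{sec:setup}.

\begin{theorem}\label{thm:purity}
Let $S$ be a smooth variety and $S^\circ\subset S$ an open subset whose complement has codimension at least~$2$. A polarized $K$-trivial family over $S^\circ$ with klt generic fiber extends to a polarized $K$-trivial family over $S$ if and only if its moduli part descends to~$S$. The extension is unique.
\end{theorem}

The condition is Hodge-theoretic, and it holds automatically when the periods degenerate only along a normal crossing divisor. In that case one may choose a limit along each boundary divisor independently of the others, and the choices always fit together. The analogous statement for stable pairs is false (Example~\ref{ex:pairs}).

The proof combines several known ideas. The moduli part is that of Kawamata and Ambro \cite{Kaw98,Amb04}; its relation to local stability is studied in \cite{ACSS}. That log canonicity along a system of coordinates forces flatness is due to Koll\'ar \cite{Kol23}. Koll\'ar and Xu \cite{KX20} construct $K$-trivial families after an alteration of the base. Extension across a codimension two point by a reflexive section ring is used for boundary polarized Calabi--Yau pairs in \cite{ABB}, and Blum and Liu \cite{BL26} work with such pairs over regular bases of higher dimension. Flat models over a normal crossing base are classical for elliptic curves \cite{Nak02}, and locally come from Mumford's construction for abelian varieties \cite{FC90}. Engel \cite{Eng26} builds multiparameter Kulikov models by deformation theory. Our contribution is to combine the Hodge-theoretic condition with these birational arguments so that the base is never modified, and to reach every fan through its Cox construction.

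We note the limits of the results. The extension depends on the limits chosen along the boundary divisors, and we do not describe the deeper fibers explicitly. Without the divisor $R$, the fibers are not claimed to separate boundary points. Strictly semitoroidal compactifications are not covered.

\medskip

Section~\ref{sec:setup} recalls $K$-trivial families, moduli parts and stable limits, and sets up the universal families. Section~\ref{sec:purity} proves Theorem~\ref{thm:purity}. In Section~\ref{sec:toroidal} we construct $\cF^\Sigma$ and prove Theorem~\ref{thm:main}, in a form which applies to any toroidal embedding. Section~\ref{sec:pairs} proves Theorem~\ref{thm:pairs}, and Section~\ref{sec:examples} shows that the hypotheses are needed.

\smallskip
All varieties are defined over $\bC$. For singularities of pairs we follow \cite{Kol13}.

\section{General setup}
\label{sec:setup}

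\subsection{$K$-trivial families}

\begin{definition}
A \emph{$K$-trivial family} over a reduced base $S$ is a flat projective morphism $f\colon X\to S$ with connected slc fibers, such that $\omega_{X/S}^{[m]}$ is the pullback of a line bundle on $S$ for some $m>0$. A \emph{polarization} is an $f$-ample line bundle $L$. An extension of a polarized family is required to extend some positive power of $L$.
\end{definition}

These are locally stable morphisms in the sense of \cite[Ch.~4]{Kol23}. They are preserved by base change to reduced schemes, and $\omega_{X/S}^{[m]}$ commutes with such base change. If $S$ is normal and the generic fiber is klt, then $X$ is normal.

\begin{theorem}[{\cite[Thm.~4.54]{Kol23}}]\label{thm:kollar}
Let $t_1,\dots,t_d$ be coordinates at a point $s$ of a smooth variety $S$. Let $f\colon X\to S$ be a surjective morphism from a normal variety with $K_X$ $\bQ$-Cartier. Then $(X,\dv(t_1\cdots t_d))$ is lc near $f^{-1}(s)$ if and only if $f$ is flat along $f^{-1}(s)$ and this fiber is slc.
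\end{theorem}

It matters that nothing is assumed about the dimension of the fiber. We need the forward direction only when $X$ is klt, hence Cohen--Macaulay, and recall why it holds. By induction and adjunction, the scheme $X_j=\{t_1=\dots=t_j=0\}$ is Cohen--Macaulay and $(X_j,\dv(t_{j+1}\cdots t_d))$ is slc. In particular $t_{j+1}$ vanishes on no component of $X_j$. So $t_1,\dots,t_d$ is a regular sequence.

\subsection{The moduli part}
\label{sec:moduli}

Let $S$ be a smooth variety and $X_K$ a geometrically connected projective klt variety over $K=\bC(S)$. Let $\sigma$ be a nowhere vanishing section of $\omega_{X_K}^{[m]}$. For a nonzero rational top form $\eta$ on $S$, the product $\Omega=\sigma\otimes\eta^m$ is a rational $m$-canonical form on the total space of any model of $X_K$. For a prime divisor $P$ on a normal model, put
\[
 a_\eta(\ord_P)=1+\tfrac1m\ord_P\Omega,
\]
and extend $a_\eta$ homogeneously to positive multiples of $\ord_P$. If $\Omega$ has no zeros or poles on a normal model $X$, then $a_\eta$ is the log discrepancy function of $X$.

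Let $E$ be a prime divisor on a smooth birational model $S'\to S$, and let $\eta'$ generate $\omega_{S'}$ at the generic point of $E$. Define
\[
 \mu_\sigma(E)=\min\big\{a_{\eta'}(w)\ \big|\ w \text{ divisorial},\ w|_K=\ord_E\big\}-1.
\]
The minimum is a log canonical threshold, so it is attained on a log resolution. The b-divisor $\sum\mu_\sigma(E)E$ is the \emph{moduli part} of \cite{Kaw98,Amb04}. It \emph{descends to $S$} if it is the pullback of its trace $\sum_{E\subset S}\mu_\sigma(E)E$. This property does not depend on $\sigma$ or $m$.

\begin{lemma}\label{lem:zero}
Suppose that $X_K$ extends to a $K$-trivial family $X$ over the generic point of $E$, and that $\sigma$ generates $\omega^{[m]}_{X/S'}$ there. Then $\mu_\sigma(E)=0$.
\end{lemma}
\begin{proof}
Over the generic point of $E$, the function $a_{\eta'}$ is the log discrepancy of $X$, and $(X,f^*E)$ is lc by Theorem~\ref{thm:kollar}. So $a_{\eta'}(w)\ge1$ whenever $w|_K=\ord_E$. Equality holds for the components of the reduced divisor $f^*E$.
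\end{proof}

\subsection{Families with smooth periods}

For an $m$-canonical form on a smooth fiber, write $\|\sigma\|=\big(\int|\sigma|^{2/m}\big)^{m/2}$.

\begin{definition}\label{def:periods}
A $K$-trivial family $f\colon X\to U$ over a smooth variety, with smooth generic fiber, has \emph{smooth periods} if one of the following holds.
\begin{enumerate}
\item[(a)] The morphism $f$ is smooth.
\item[(b)] There is a polarized variation of integral Hodge structure on all of $U$ whose smallest Hodge subbundle $\cN$ has rank one. Over a dense open subset there is an algebraic isomorphism $f_*\omega_{X/U}^{m}\simeq\cN^{k}$, for some $m,k>0$, under which $\|\cdot\|$ is a constant multiple of the Hodge norm.
\end{enumerate}
\end{definition}

The next lemma is a form of the stabilization theorem of \cite{Kaw98,Amb04}. We include a proof because singular fibers are allowed in case (b).

\begin{lemma}\label{lem:descends}
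Let $D$ be a normal crossing divisor on a smooth variety $S$. If a $K$-trivial family over $S\setminus D$ has smooth periods, then its moduli part descends to~$S$.
\end{lemma}
\begin{proof}
The question is local on $S$. In case (a), let $m$ be the order of the canonical class of the fibers. Shrink $S$ so that $f_*\omega^m$ has a generator $\sigma$ over $S\setminus D$. The $m$th root of $\sigma$ defines an \'etale cover of $X$ whose fibers are connected and have trivial canonical bundle. Its primitive middle cohomology satisfies (b), with $k=m$.

So assume (b). Let $E\subset S'$ be a divisor over $S$, and let $\gamma(t)$ be a disk meeting $E$ transversally at a general point. Integration in coordinates on a log resolution gives
\begin{equation}\label{eq:growth}
 \log\|\sigma(\gamma(t))\|=m\mu_\sigma(E)\log|t|+O(\log|\log|t||),
\end{equation}
see \cite{BJ17}. Near the image of $\gamma(0)$ in $S$, take roots of the equations of $D$ to make the monodromy unipotent. By the nilpotent orbit theorem \cite[Thm.~4.12]{Sch73}, $\cN$ extends to a subbundle of the Deligne extension. This extension commutes with pullback to any disk not contained in $D$. By \cite[Thm.~6.6]{Sch73}, a frame $\tau$ of the extended $\cN$ satisfies $\log\|\tau\|=O(\log|\log|t||)$ along every such disk.

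Write $\sigma=u\tau^k$ with $u$ meromorphic. The divisor of $u$ is invariant under the covering group, so it is the pullback of a $\bQ$-divisor $M$ on $S$, which does not depend on $E$. Comparing with \eqref{eq:growth} gives $m\mu_\sigma(E)=\ord_E(M)$ for every $E$.
\end{proof}

\subsection{KSBA stable limits}

Let $X$ be a projective slc variety with $K_X\sim_\bQ0$ and $R\ge0$ an ample $\bQ$-Cartier divisor. The pair $(X,\epsilon R)$ is \emph{KSBA stable} for $0<\epsilon\ll1$ if and only if $R$ contains no lc center of $X$. Here the irreducible components count as lc centers. Stable pairs with fixed invariants have a projective coarse moduli space \cite{Kol23}.

\begin{theorem}[\cite{KX20,Bir23}]\label{thm:limit}
Let $\cO$ be a discrete valuation ring essentially of finite type over $\bC$, with fraction field $K$. Let $X_K$ be a projective klt variety with torsion canonical class and $\Theta\ge0$ an ample divisor on it. After a finite extension of $\cO$, the variety $X_K$ extends to a $K$-trivial family in which the closure of $\Theta$ is $\bQ$-Cartier and ample and contains no lc center of the special fiber. This \emph{stable model} is unique.
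\end{theorem}

\begin{lemma}\label{lem:roots}
There is an integer $e_0>0$ such that the stable model exists over every extension of discrete valuation rings $\cO\subset\cO_1$, essentially of finite type, whose ramification index is divisible by $e_0$.
\end{lemma}
\begin{proof}
Choose a finite Galois extension $K'/K$ over which the stable model exists, and let $e_0$ be its ramification index. By Abhyankar's lemma, the normalization of $\cO_1$ in a compositum with $K'$ is \'etale over $\cO_1$. By uniqueness the Galois group acts on the pulled back stable model, which therefore descends to $\cO_1$.
\end{proof}

Uniqueness also shows that the stack of polarized klt varieties with torsion canonical class is separated. Indeed, if the special fiber is klt, then the family is the stable model for any divisor $\Theta$ in a multiple of the polarization.

\subsection{Period spaces and their universal families}
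\label{sec:universal}

Let $F=\Gamma\backslash\bD$ be as in Theorem~\ref{thm:main}. Some points of $F$ are not periods of smooth polarized varieties, so we specify the family.

\begin{proposition}\label{prop:universal}
Let $\Gamma'\subset\Gamma$ be a neat normal subgroup of finite index. The universal family of smooth polarized varieties extends to a $\Gamma/\Gamma'$-equivariant polarized $K$-trivial family over all of $U=\Gamma'\backslash\bD$. It has smooth periods.
\end{proposition}
\begin{proof}
In all cases a multiple of the polarization is represented by an equivariant line bundle. For abelian varieties, take the universal abelian scheme.

For K3 surfaces and hyperk\"ahler manifolds, $\Gamma$ is the group of monodromy operators on $H^2$ fixing the polarization $h$. For the listed deformation types, automorphisms act faithfully on $H^2$, see \cite{Bea83,HT13,MW17}. By the Torelli theorem \cite[Thm.~1.10]{Mar11}, a dense Zariski open subset of $U$ therefore carries a universal family.

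Every $p\in\bD$ is the period of a marked manifold, in the given component of marked moduli, on which $h$ is big and nef. This holds because such marked manifolds correspond to the K\"ahler-type chambers of the positive cone \cite[Thm.~5.16]{Mar11}, and these chambers are locally finite \cite{AV17}. Take its polarized Kuranishi family. By basepoint freeness and Kawamata--Viehweg vanishing, the relative ample model is a flat family of $K$-trivial varieties with canonical singularities over a neighborhood of $p$. It agrees with the universal family on a dense open subset. By separatedness, these local families glue equivariantly to a holomorphic extension of the classifying map. A holomorphic extension of a rational map on a normal variety is algebraic.

Condition (b) of Definition~\ref{def:periods} holds for the variation $h^\perp\subset H^2$. In dimension $2n$ one takes $m=1$, $k=n$ and uses the Fujiki relation.

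For Enriques surfaces, let $\Gamma$ be the group of monodromy operators of the K3 cover which commute with the Enriques involution and fix $h$. It acts on $\bD$ with finite kernel, cf.~\cite[Sec.~2.3]{AEGS}. Pull back the family of polarized K3 surfaces to $U$. The involution extends over $U$, since the automorphism scheme is finite over $U$. Its fixed locus in the smooth locus of the family is smooth over $U$ and misses the general fiber, so it is empty. Thus it has finitely many fixed points on each fiber, and the quotient is a $K$-trivial family. Condition (b) holds with $m=k=2$.
\end{proof}

\section{Extension over a smooth base}
\label{sec:purity}

\begin{proof}[Proof of Theorem~\ref{thm:purity}]
Write $f^\circ\colon X^\circ\to S^\circ$ for the family, $L$ for the polarization, $j\colon S^\circ\to S$ for the inclusion, and $Z=S\setminus S^\circ$.

\smallskip
\emph{Uniqueness and necessity.} Let $X\to S$ be an extension. It is normal, and by flatness $X\setminus X^\circ$ has codimension at least $2$. So
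\begin{equation}\label{eq:proj}
 X=\Proj_S\bigoplus_{k\ge0}j_*f^\circ_*L^k.
\end{equation}
This proves uniqueness. Locally on $S$, choose a generator $\sigma$ of $\omega^{[m]}_{X/S}$. It remains a generator after pullback to any smooth birational model of $S$. By Lemma~\ref{lem:zero}, $\mu_\sigma(E)=0$ for all $E$ over $S$. So the moduli part descends.

\smallskip
Now assume that it descends. By uniqueness we may work locally on $S$. Line bundles on $S^\circ$ extend to $S$. So we may assume that $S$ is affine, that $\omega_S$ has a generator $\eta$, and that $\omega^{[m]}_{X^\circ/S^\circ}$ has a generator $\sigma$. Put $\Omega=\sigma\otimes\eta^m$ and $a=a_\eta$. The form $\Omega$ has no zeros or poles on $X^\circ$.

\smallskip
\emph{Step 1: an inequality.} Let $A_S$ be the log discrepancy function of $S$. We claim that every divisorial valuation $w$ of $\bC(X^\circ)$ with a center on $S$ satisfies
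\begin{equation}\label{eq:key}
 a(w)>0\qquad\text{and}\qquad a(w)\ge A_S(w|_K).
\end{equation}
If $w|_K$ is trivial, this holds because the generic fiber is klt. Otherwise $w|_K$ is divisorial, and after scaling $w|_K=\ord_E$. By Lemma~\ref{lem:zero}, the trace of the moduli part on $S$ is zero. Since it descends, $\mu_\sigma(E)=0$. The form $\eta$ vanishes along $E$ to order $A_S(\ord_E)-1$. So, with $\eta'$ as in Section~\ref{sec:moduli},
\[
 a(w)=a_{\eta'}(w)+A_S(\ord_E)-1\ge A_S(\ord_E)>0.
\]

\emph{Step 2: a model with no divisors over $Z$.} Replacing $L$ by a power, write $L=\cO(\Theta)$ with $\Theta\ge0$. Choose a smooth variety $Y$ and a projective morphism $g\colon Y\to S$ such that $Y^\circ=g^{-1}(S^\circ)$ is a resolution $p\colon Y^\circ\to X^\circ$. Let $B$ be the closure of $p^*\Theta$ in $Y$. Let $P_1,\dots,P_l$ be the prime divisors of $Y$ which are $p$-exceptional or lie over $Z$. We may assume that $B+\sum P_i$ has simple normal crossings. With $a_i=a(\ord_{P_i})>0$, the form $\Omega$ gives
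\[
 K_Y\sim_\bQ\sum(a_i-1)P_i.
\]

By Nakayama's lemma \cite[III.5.10]{Nak04}, there is an effective divisor $N$ on $Y$, with image of codimension at least $2$ in $S$, such that $g_*\cO(k(B+N))$ is reflexive for all $k\ge1$. Since $f^\circ$ is equidimensional, $N$ is supported on $\bigcup P_i$. Reflexivity gives
\[
 H^0(Y,k(B+N))=H^0(Y^\circ,k(B+N))=H^0(X^\circ,k\Theta).
\]
Let $N'\ge N$ be a $\bQ$-divisor supported on $\bigcup P_i$. Every section of $k(B+N')$ restricts to a section of $k\Theta$ on $X^\circ$. So, for divisible $k$,
\begin{equation}\label{eq:sections}
 H^0(Y,k(B+N'))=H^0(Y,k(B+N))=H^0(X^\circ,k\Theta).
\end{equation}

Fix a rational number $0<\delta<\min(1,a_1,\dots,a_l)$. For rational $\epsilon>0$ put
\[
 \Delta=\epsilon B+(1-\delta)\sum P_i,\qquad N'=\frac1\epsilon\sum(a_i-\delta)P_i.
\]
Take $\epsilon$ so small that $(Y,\Delta)$ is klt and every $P_i$ has positive coefficient in $N'-N$. The divisor $K_Y+\Delta\sim_\bQ\epsilon(B+N')$ is big over $S$. By \cite[Thm.~1.2]{BCHM}, the pair $(Y,\Delta)$ has a log canonical model $f\colon X\to S$, and $Y\dashrightarrow X$ is a birational contraction.

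By \eqref{eq:sections}, $X$ is given by \eqref{eq:proj}. So it restricts to $X^\circ$ over $S^\circ$, and a power of $L$ extends to an $f$-ample line bundle. Also by \eqref{eq:sections}, every $P_i$ lies in the stable base locus of $K_Y+\Delta$, so it is contracted. Hence every prime divisor of $X$ meets $X^\circ$, and $\Omega$ has no zeros or poles on $X$.

\smallskip
\emph{Step 3: flatness.} We now have $mK_X\sim0$, and $a$ is the log discrepancy function of $X$. By \eqref{eq:key}, $X$ is klt. Let $t_1,\dots,t_d$ be coordinates at any point $s\in S$. Shrink $S$ so that $\dv(t_1\cdots t_d)$ has simple normal crossings. The pair $(S,\dv(t_1\cdots t_d))$ is lc, so \eqref{eq:key} gives
\[
 a(w)\ge A_S(w|_K)\ge w(t_1\cdots t_d)
\]
for all $w$. Thus $(X,\dv(t_1\cdots t_d))$ is lc. By Theorem~\ref{thm:kollar}, $f$ is flat along $f^{-1}(s)$ and this fiber is slc. The fibers are connected because $S$ is normal.
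\end{proof}

The proof also gives a higher-dimensional counterpart of the Kulikov and dlt models over a curve.

\begin{corollary}\label{cor:minimal}
In Theorem~\ref{thm:purity}, suppose that the generic fiber is smooth and that the moduli part descends. Then the extension $X$ has canonical singularities, and every minimal model over $S$ of a resolution of $X$ is a $K$-trivial family.
\end{corollary}
\begin{proof}
For a prime divisor $P$ over $X$ we have $a(\ord_P)\ge1$. This follows from \eqref{eq:key} if $P$ does not dominate $S$, and from the smoothness of the generic fiber if it does. So $X$ is canonical with $K_X$ trivial over $S$, and every minimal model is crepant birational to it. Thus $\Omega$ has no zeros or poles on a minimal model, and Step~3 applies.
\end{proof}

\begin{remark}
For the varieties of Theorem~\ref{thm:main}, the moduli part is the pullback of an ample class on the Baily--Borel compactification. So it descends to $S$ exactly when the period map from $S$ to that compactification is a morphism. Baily--Borel compactifications for general Calabi--Yau varieties are constructed in \cite{BFMT}. We do not use this remark below.
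\end{remark}

\section{Toroidal compactifications and their Cox stacks}
\label{sec:toroidal}

\subsection{The Cox stack}
\label{sec:cox}

Let $U\subset\oU$ be a toroidal embedding with an action of a finite group $G$. We allow $\oU$ to be a separated algebraic space. Assume that the boundary divisors $D_1,\dots,D_r$ have no self-intersections. For an integer $e>0$, put
\[
 S=\Spec_{\oU}\bigoplus_{c\in\bZ^r}\cO_{\oU}\Big(\sum_i\Big\lfloor\frac{c_i}e\Big\rfloor D_i\Big),
 \qquad H=\bG_m^r\rtimes G,
 \qquad \cU_e=[S/H].
\]
The torus acts by the grading, and $G$ permutes the $D_i$. This is the construction of Cox \cite{Cox95}, with roots; see \cite{Sat13} for general log smooth schemes. The degree zero part is $\cO_{\oU}$, so $\oU/G$ is the good moduli space of $\cU_e$. The preimage of $U$ in $S$ is $U\times\bG_m^r$, so $[U/G]$ is open in $\cU_e$.

\begin{lemma}\label{lem:cox}
The space $S$ is smooth, and $D=S\setminus(U\times\bG_m^r)$ is a normal crossing divisor. Each component of $D$ dominates some $D_i$, with ramification index $e$. The stabilizers of $H$ on $S$ are finite if and only if all cones of $\oU$ are simplicial.
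\end{lemma}
\begin{proof}
\'Etale locally, $\oU$ is an affine toric variety with torus $T$ and character lattice $\Lambda$. Say that $D_1,\dots,D_k$ correspond to the primitive ray generators $n_1,\dots,n_k$ and the other $D_i$ are empty. The algebra above is then the algebra of the monoid
\[
 \{(u,c)\in\Lambda\times\bZ^r\mid c_i+e\langle u,n_i\rangle\ge0\text{ for }i\le k\}.
\]
In the variables $b_i=c_i+e\langle u,n_i\rangle$ this monoid is $\Lambda\times\bZ_{\ge0}^k\times\bZ^{r-k}$. So $S=T\times\bA^k\times\bG_m^{r-k}$. If $x_1,\dots,x_k$ are the coordinates on $\bA^k$, the character $u$ pulls back to a unit times $\prod x_i^{e\langle u,n_i\rangle}$. This gives the first two statements. The largest stabilizer in $\bG_m^r$ occurs at $x_1=\dots=x_k=0$. It is the kernel of the map $\bG_m^k\to T$ given by $en_1,\dots,en_k$, which is finite exactly when the $n_i$ are independent.
\end{proof}

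\subsection{The main theorem}

\begin{theorem}\label{thm:toroidal}
Let $(X,L)\to U$ be a $G$-equivariant polarized $K$-trivial family with smooth periods. For all sufficiently divisible $e$, it extends to a polarized $K$-trivial family over $\cU_e$. Moreover, any choice of polarized $K$-trivial extensions over the generic points of the boundary divisors of $\cU_e$ comes from a unique extension over~$\cU_e$.
\end{theorem}
\begin{proof}
Pull the family back to $S\setminus D=U\times\bG_m^r$. It still has smooth periods. By Lemmas~\ref{lem:cox} and \ref{lem:descends}, its moduli part descends to $S$.

Suppose that $H$-equivariant polarized extensions are given over the generic points of $D$. They spread out to a polarized $K$-trivial family over an open set $S^\circ\supset S\setminus D$ with complement of codimension at least $2$. By Theorem~\ref{thm:purity} this family extends uniquely over $S$. If $S$ is an algebraic space, we apply that theorem on \'etale charts and glue by uniqueness.

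By \eqref{eq:proj}, the extension is $\Proj_S\bigoplus\cE_k$. Here $\cE_k$, for divisible $k$, consists of the sections of $L^k$ over $S\setminus D$ which are regular on the chosen models at the generic points of $D$. This condition is $H$-invariant, so the sheaves $\cE_k$ are $H$-equivariant. The extension therefore descends to $\cU_e$. This proves the second statement.

It remains to produce equivariant extensions at the generic points of $D$. Take a nonzero section of a power of $L$ on the generic fiber of $X\to U$, and let $\theta$ be the product of its $G$-translates. Its divisor $\Theta$ is ample and $G$-invariant. Let $e$ be divisible by the integers of Lemma~\ref{lem:roots} for the local rings of $\oU$ at $D_1,\dots,D_r$. By Lemma~\ref{lem:cox}, the stable model of $(X,\epsilon\Theta)$ exists over each generic point of $D$. The closure of $\Theta$ extends a power of $L$ to an ample line bundle there. Since $\theta$ is $H$-invariant and stable models are unique, these extensions are $H$-equivariant.
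\end{proof}

In particular, Theorem~\ref{thm:toroidal} applies to every smooth polarized family of manifolds with torsion canonical class over the interior of a toroidal embedding.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index, $\Sigma$ defines a toroidal embedding $U=\Gamma'\backslash\bD\subset\oU$, and $\oF^\Sigma=\oU/G$ with $G=\Gamma/\Gamma'$, see \cite{AMRT}. A boundary divisor has a self-intersection only if two distinct rays of one cone are $\Gamma'$-equivalent.

To exclude this, view the rays in the rational Lie algebra of the group, and choose generators for them $\Gamma$-equivariantly. There are finitely many $\Gamma$-orbits of cones. So the generators lie in one $\Gamma$-stable lattice, and for some integer $\ell$ the generators of each cone are distinct modulo $\ell$. Take $\Gamma'$ acting trivially on this lattice modulo $\ell$.

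Now apply Theorem~\ref{thm:toroidal} to the family of Proposition~\ref{prop:universal}, and put $\cF^\Sigma=\cU_e$. The remaining assertions follow from Lemma~\ref{lem:cox}.
\end{proof}

\section{Toroidal compactifications as spaces of pairs}
\label{sec:pairs}

Keep the notation of Section~\ref{sec:cox}. Assume that the cones are simplicial and that $M=\oU/G$ is projective. Let $q\colon S\to M$ be the quotient map.

\begin{proposition}\label{prop:divisor}
Let $f\colon X\to S$ be an $H$-equivariant $K$-trivial family of positive relative dimension, with klt generic fiber and an $H$-linearized polarization $L$. There is an $H$-invariant ample relative Cartier divisor $R\ge0$ such that:
\begin{enumerate}
\item No $R_s$ contains a positive-dimensional lc center of $X_s$.
\item The set of $s$ for which $R_s$ contains a zero-dimensional lc center has codimension at least $2$.
\item If $(X_s,R_s)\simeq(X_{s'},R_{s'})$, then $q(s)=q(s')$.
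\end{enumerate}
\end{proposition}
\begin{proof}
The stabilizers of $H$ on $S$ are finite, so the fibers of $q$ are closed orbits. Let
\[
 Y=\Proj_M\bigoplus_{k\ge0}(q_*f_*L^k)^H,
\]
a projective variety. For $x\in X_s$ and large divisible $k$, some section of $L^k|_{X_s}$ is invariant under the stabilizer of $s$ and nonzero at $x$. Since $H$ is reductive, it lifts to an $H$-invariant section over a neighborhood of $q(s)$. So there is a morphism $\pi\colon X\to Y$, and it is finite on each $X_s$.

Let $A_1$ be a very ample line bundle on $Y$ whose pullback is a power of $L$ twisted from $M$. Let $A_2$ be the pullback to $Y$ of a very ample line bundle on $M$, and put $A=A_1\otimes A_2$. We take $R=\pi^*\dv(\rho)$ for a general $\rho\in H^0(Y,A^j)$ with $j\gg0$.

By Noetherian induction and log resolution, the lc centers of the fibers move in finitely many algebraic families. Each is parameterized by a variety quasi-finite over $S$. Vanishing on a positive-dimensional subvariety of $Y$ imposes at least $j+1$ conditions on $\rho$. So (1) holds for $j\ge\dim S$. In particular, $R$ is a relative Cartier divisor.

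The generic fiber is klt, so the families of zero-dimensional lc centers have dimension at most $\dim S-1$. A general member of a basepoint free system lowers this dimension by one. This gives (2).

For (3), let $I$ be the scheme of triples $(s,s',\phi)$, where $q(s)\ne q(s')$ and $\phi\colon X_s\to X_{s'}$ is an isomorphism preserving the numerical class of $L$. The graphs of these isomorphisms have a fixed Hilbert polynomial. So $I$ is of finite type, and it does not depend on $j$. Any isomorphism of pairs violating (3) is a point of $I$.

Fix a triple. Choose a section of $A_2$, pulled back from $M$, which vanishes at $q(s')$ but not at $q(s)$. Its multiples form a subspace $W\subset H^0(Y,A^j)$. This subspace vanishes on $X_{s'}$, and its restriction to $X_s$ has dimension at least $j$. Along a coset of $W$ the divisor $R_{s'}$ is constant, so the equation $R_s=\phi^*R_{s'}$ confines $\rho|_{X_s}$ to a line. Hence this equation holds in codimension at least $j-1$. For $j-1>\dim I$, a general $\rho$ satisfies it for no triple.
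\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Part (1) is Proposition~\ref{prop:divisor} applied to the family of Theorem~\ref{thm:main}. Codimensions of invariant subsets are the same in $S$ and in $M=\oF^\Sigma$, since all orbits have the same dimension.

For (2), apply the proposition to $X\times C\to S$. The lc centers of $X_s\times C$ are the products with $C$ of the lc centers of $X_s$. None of them is a point. So all the pairs are stable, for a uniform small $\epsilon$ by Noetherian induction. We get a morphism from $\oF^\Sigma$ to the coarse KSBA moduli space. It is proper and injective, hence finite and birational onto its image, which is the closure of the image of $F$. Since $\oF^\Sigma$ is normal, it is the normalization of this closure.
\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{Two failures of extension over a smooth base}

\begin{example}
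The condition on the moduli part in Theorem~\ref{thm:purity} is not automatic. Let $P,Q$ span a Lefschetz pencil of plane cubics. The curves $xP+yQ=0$ form a polarized $K$-trivial family over $\bA^2\setminus0$. The residue form $\sigma$ is homogeneous of degree $-1$ in $(x,y)$. So $\mu_\sigma(E)=-1$ for the exceptional curve $E$ of the blowup of the origin, and there is no extension.
\end{example}

\begin{example}\label{ex:pairs}
Theorem~\ref{thm:purity} fails for stable pairs. Near the origin of the $(x,y)$-plane, take the Weierstrass family $v^2=u^3+u^2+xy$ with the divisor $R=\{u=x+y\}$. The fibers are smooth off $xy=0$, and the pairs are stable off the origin. By uniqueness, a stable extension would have to be the Weierstrass family itself. But in that family $R$ passes through the node of the central fiber.
\end{example}

\subsection{A fan for which infinite stabilizers are necessary}

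Let $F$ be the moduli space of principally polarized abelian surfaces with full level $4$ structure. Consider the cone of binary quadratic forms spanned by
\[
 x^2,\quad (x+y)^2,\quad y^2,\quad (x-y)^2.
\]
It is the cone over an ideal quadrilateral which is a fundamental domain for the level $2$ subgroup of $\mathrm{PSL}_2(\bZ)$. So its translates form an admissible fan at a $0$-cusp. Choose any admissible fans at the other $0$-cusps, and let $p\in\oF^\Sigma$ be the point corresponding to this cone.

\begin{proposition}\label{prop:square}
The universal abelian surface does not extend to a $K$-trivial family over any normal finite cover of an \'etale neighborhood of $p$. In particular, it does not extend over a separated Deligne--Mumford compactification of $F$ with coarse space $\oF^\Sigma$.
\end{proposition}
\begin{proof}
First consider a $K$-trivial family $X$ over a pointed curve which is a degeneration of abelian surfaces of toric rank one. After base change it is birational to a Mumford model $X'$, whose central fiber is a cycle of $\bP^1$-bundles over an elliptic curve $E$. A circle in a fiber $\bC^*\subset\bP^1$ spans the image of the logarithm of monodromy in $H_1(X_t,\bQ)$. By Lemma~\ref{lem:zero}, the pairs $(X,X_0)$ and $(X',X'_0)$ have the same log discrepancies. We draw two conclusions.

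\smallskip
(i) \emph{$X_0$ is not normal.} Otherwise it is birational to $E\times\bP^1$, as every lc place of $(X',X_0')$ is. Then $h^1(\cO_{X_0})\le1$. But $h^1(\cO_{X_0})=2$, because $h^1(\cO)$ is constant in flat projective families of slc varieties \cite{KK10}, \cite[Cor.~6.32]{Kol13}.

\smallskip
(ii) \emph{At a general point of a double curve of $X_0$, where $X$ is given by $uv=t^k$, the circle $|u|=|v|$ spans the image of the logarithm of monodromy.} Indeed, the monomial valuation with equal weights on $u,v$ is an lc place. After a further base change it is a component of $X'_0$. This component has a unique ruling. On a general line of the ruling, the poles of the residue form are the two points $u/v=0,\infty$ in one model and the two double points in the other. So our circle winds once around $\bC^*\subset\bP^1$.

\smallskip
Now suppose that a $K$-trivial family $X\to T$ exists over a cover as in the statement, and let $p'\in T$ lie over $p$. Let $D_1,\dots,D_4$ be the boundary divisors through $p$. The images of their monodromy logarithms are four distinct lines in $H_1(X_t,\bQ)$, corresponding to $x,x+y,y,x-y$.

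Choose a divisor $D'\ni p'$ over $D_1$. By (i), its general fiber has a double curve. The limit of these curves contains a curve in the singular locus of $X_{p'}$. At a general point of it $X_{p'}$ has a double normal crossing, so $X$ has an analytic equation
\[
 uv=g(t,z),\qquad t\in T,\quad |z|\ll1.
\]
The function $g$ vanishes for all $z$ when $t$ lies on a branch of $D'$.

Consider the connected set of $(t,z)$ for which $t$ is not in the boundary and $g(t,z)\ne0$. Over it, the circle $|u|=|v|$ defines a flat section $\gamma$ of $H_1(X_t,\bQ)$. By (ii), $\gamma$ spans the line belonging to $D_1$, so it is nonzero. Hence $g$ has no zeros with $t$ outside the boundary, since near such a zero the circle would shrink to a point in a smooth family.

Thus the zero set of $g$ is pulled back from a union of boundary divisors of $T$. By (ii) again, $\gamma$ spans the monodromy line of each of them, so they all lie over $D_1$. The norm of $g(t,0)$ from the germ $(T,p')$ is therefore a function near $p$ vanishing exactly on $D_1$. But $D_1$ is not $\bQ$-Cartier at $p$: a linear function vanishing on three of our four rays vanishes on the fourth. This is a contradiction.
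\end{proof}

\end{document}
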